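\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\begin{center}
\textbf{\large Any Finite Group Acting Smoothly on a Sphere\\ is Linear in Quasi-Polynomial Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\noindent\textbf{Abstract}
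A finite $p$-group which acts faithfully on the sphere $S^{d-1}$ embeds in the orthogonal group $\mathrm{O}(d)$, by a theorem of Dotzel and Hamrick (1981). We find the order of magnitude of the corresponding bound for arbitrary finite groups. Any finite group acting smoothly and faithfully on $S^{d-1}$ embeds in $\mathrm{O}(n)$ with $n\le d^{C\log d}$, where $C$ is an absolute constant. The group of combinatorial automorphisms of a convex $d$-polytope obeys the same bound, up to an additional $2d$ for each prime dividing its order. Both bounds are optimal except for the value of $C$: we build groups which act smoothly on $S^{d-1}$, are the automorphism groups of convex $d$-polytopes, and require $n\ge d^{(1-o(1))\log_2 d}$.

\medskip

\noindent\textbf{Keywords} Automorphism, convex polytope, group action, sphere, faithful representation

\medskip

\noindent\textbf{AMS-classification} 52B15; 57S17; 57S25; 20C15

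\section{Introduction}\label{sec_intro}

The \textsl{representation dimension} $\rdim(G)$ of a finite group $G$ is the least $n$ such that $G$ embeds in $\mathrm{O}(n)$. It is also the least dimension of a convex polytope whose isometry group is $G$ (Chirvasitu, Ladisch and Sober\'on, 2021). Schulte and Williams (2015) showed that every finite group is the group of combinatorial automorphisms of a convex polytope. Doignon (2018) obtained a binary polytope in which all these automorphisms come from isometries, and he discussed how to lower its dimension. Schulte, Sober\'on and Williams (2021) then introduced the least dimension of a polytope with combinatorial automorphism group $G$. How far below $\rdim(G)$ can it be?

The boundary of a polytope is a sphere, and the same question is a basic one about transformation groups: if $G$ acts faithfully on $S^{d-1}$, how large can $\rdim(G)$ be? For $p$-groups it is at most $d$ (Dotzel and Hamrick, 1981). Zimmermann (2017) found topological actions with $\rdim(G)>d$ and asked about smooth ones. For smooth actions some bound in terms of $d$ exists, because $G$ has an abelian subgroup of bounded index (Mundet i Riera, 2019). However, the symmetric groups show that any bound on that index is superexponential in $d$. We prove that the correct order of magnitude is quasi-polynomial. All logarithms are in base $2$.

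\begin{theorem}\label{theorem}
There is a constant $C$ for which the following hold, where $d\ge2$:
\begin{enumerate}[\quad\rm(i)]\itemsep0.3em
\item if a finite group $G$ acts smoothly and faithfully on a closed manifold having the integral homology of $S^{d-1}$, then
$$\rdim(G)\;\le\; d^{\,C\log d};$$
\item if $G$ is the group of combinatorial automorphisms of a convex $d$-polytope, and $w$ is the number of primes dividing $|G|$, then
$$\rdim(G)\;\le\; d^{\,C\log d}+2dw;$$
\item for every large $d$ there is a group $G_d$, with $\log|G_d|=O(\log^2d)$, which acts smoothly and faithfully on $S^{d-1}$, is the group of combinatorial automorphisms of a convex $d$-polytope, and satisfies
$$\rdim(G_d)\;\ge\; d^{\,(1-o(1))\log d}.$$
\end{enumerate}
\end{theorem}

Thus the least $n$ such that $\mathrm{O}(n)$ contains a copy of every finite group of diffeomorphisms of $S^{d-1}$ is $2^{\Theta(\log^2d)}$. In particular no polynomial bound holds, either for spheres or for polytopes.

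The upper bounds take three steps, and they rely on the classification of the finite simple groups. In Section~\ref{sec_model} we recall the linear models of the $p$-subgroups of $G$ and bound the orbits of their constituents. In Section~\ref{sec_minimal} we use these models to build, for any minimal normal subgroup, a small representation of $G$ which is nontrivial on it. The number of primes dividing $|G|$ is not bounded in terms of $d$, so we cannot simply add up these representations. Section~\ref{sec_large} treats all the large primes together. The lower bound is independent of these three sections: it rests on a vector bundle of rank two which we build in Section~\ref{sec_bundle}. We complete the proof in Section~\ref{sec_proof}, and indicate there what remains open.

We note that Guazzi and Zimmermann (2013) proved that only finitely many nonabelian simple groups act smoothly on homology spheres of a given dimension. Proposition~\ref{prop_simple} below is a polynomial version of their result, valid for all simple sections.

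\section{Building a Linear Model for any $p$-Subgroup}\label{sec_model}

In Sections~\ref{sec_model}--\ref{sec_large}, the finite group $G$ acts faithfully and simplicially on a triangulated closed manifold $X$ having the integral homology of $S^{d-1}$, with $d\ge2$. After a subdivision, all fixed sets are subcomplexes. This setting covers the boundary of a polytope (take the barycentric subdivision) as well as smooth actions (Illman, 1978). The constants implied by $O(\cdot)$ are absolute. Representations are complex unless we say otherwise, and we refer to Isaacs (1976) for character theory. A \textsl{section} of $G$ is a quotient of a subgroup.

Let $p$ be a prime and $P$ a $p$-subgroup of $G$. By Smith theory, the fixed set $X^P$ has the mod~$p$ homology of a sphere. We denote the dimension of this sphere by $n(P)-1$, so that $n(P)=0$ when $X^P$ is empty. The function $n$ is invariant under conjugation, and $n(1)=d$. For $P\ne1$ we have $n(P)<d$, because a proper subcomplex of $X$ has no homology in degree $d-1$.

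The theorem of Dotzel and Hamrick (1981) states that any $p$-subgroup $R$ of $G$ has a real representation $V_R$ with
$$
\dim V_R^P \;=\; n(P)\qquad\text{for all } P\le R.
$$
We keep the notation $V_R$ for its complexification, which is faithful of degree $d$. It follows that $R$ is generated by at most $2d$ elements (Isaacs, 1972). Since nonabelian simple groups have even order, we get:
\begin{quote}
[*]~if a section of $G$ is a direct product of $k$ groups of order $p$, or of $k$ nonabelian simple groups, then $k\le2d$.
\end{quote}

The \textsl{Galois class} of $\alpha\in\Irr(R)$ is the set of its Galois conjugates. Let $\mu(\alpha)$ be the sum of the multiplicities in $V_R$ of the members of this class. We call $\alpha$ \textsl{visible} when $\mu(\alpha)>0$. Visible characters have degree at most $d$, and their kernels intersect trivially.

The sum of a Galois class is rational valued. By Artin's induction theorem it is a rational combination of characters $\Ind_P^R1$, so $\mu(\alpha)$ is determined by the function $n$. Hence $\mu$ is invariant under conjugation in $G$, and we may compute it in the restriction of $V_S$ for any $p$-subgroup $S$ containing $R$.

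The next lemma is the classical Artin relation (see Reeh and Yal\c{c}{\i}n, 2018). We include its short proof.

\begin{lemma}\label{lem_artin}
Let $P<Z$ be $p$-subgroups of $G$ with $[Z:P]=p$, and let $g\in G$ normalize both. Then the order of $g$ as an automorphism of $Z/P$ divides $n(P)-n(Z)$.
\end{lemma}

\begin{proof}
We may assume that $p$ is odd, so that $n(P)-n(Z)=2k$ is even. Replace $X$ with its join with a fixed circle, and take a base point on the circle. The reduced $Z/P$-equivariant cohomology groups of $X^P$ and $X^Z$, with coefficients in $\F_p$, are free over $H^*(Z/P;\F_p)$ on single classes $u$ and $v$. By the localization theorem, restriction is bijective in high degrees. It therefore sends $u$ to a nonzero multiple of $t^kv$, where $t$ generates $H^2(Z/P;\F_p)$.

Both fixed sets are finite complexes, so the generators of their reduced mod~$p$ homology come from generators of their integral homology modulo torsion. Thus $g$ acts on $u$ and on $v$ by signs. If $g$ multiplies $t$ by $a$, we obtain $a^k=\pm1$, and so $a^{2k}=1$.
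\end{proof}

\begin{lemma}\label{lem_orbit}
Let $R$ be a $p$-subgroup of $G$.
\begin{enumerate}[\quad\rm(i)]\itemsep0.3em
\item The orbit under $N_G(R)$ of a visible character of $R$ has at most $d^3$ elements.
\item If $R$ is an abelian, normal Sylow subgroup of $G$, then its character group is generated by a $G$-invariant set of at most $d$ characters.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha\ne1$ be visible. Its orbit meets at most $d$ Galois classes. It meets each of them in $[Y:Y_\alpha]$ characters, where $Y$ is the stabilizer in $N_G(R)$ of the class of $\alpha$, and $Y_\alpha$ is the stabilizer of $\alpha$. The group $Y/Y_\alpha$ embeds in the Galois group of $\Q(\alpha)$ over $\Q$.

Let $S$ be a Sylow $p$-subgroup of $Y$; it contains $R$. Some Galois conjugate of $\alpha$ occurs in the restriction of $V_S$, and so does its whole $S$-orbit. Hence the $p$-part of $[Y:Y_\alpha]$ is at most $d$.

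Next, put $P=\ker\alpha$ and let $Z/P$ be the subgroup of order $p$ in the cyclic center of $R/P$. The values of $\alpha$ on $Z$ show that $\Q(\alpha)$ contains the $p$-th roots of unity. An element of $Y$ which centralizes $Z/P$ induces a Galois automorphism fixing these roots, thus of $p$-power order. By Lemma~\ref{lem_artin}, the $p'$-part of $[Y:Y_\alpha]$ divides $n(P)-n(Z)$. This number is at most $d$, and it is positive because $\alpha$ is visible. This proves (i).

In case (ii), the index $[Y:Y_\alpha]$ is prime to $p$, and $n(P)-n(Z)=\mu(\alpha)$. So the orbit of $\alpha$ meets each Galois class in at most $\mu(\alpha)$ characters. For each $G$-orbit of nontrivial visible Galois classes, select one $G$-orbit of characters in it. The sum of $\mu$ over all Galois classes is $d$, so we select at most $d$ characters. Their kernels intersect trivially.
\end{proof}

\section{Building a Representation for any Minimal Normal Subgroup}\label{sec_minimal}

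For a nonabelian finite simple group $T$, let $m(T)$ be the least index of a proper subgroup. We use the following consequences of the classification. The first two can be read from the tables in Kleidman and Liebeck (1990, Chapter~5), which also give the Schur multipliers. The third holds because $\sum_{\chi\in\Irr(T)}\chi(1)^{-2}$ is bounded (Liebeck and Shalev, 2005).
\begin{enumerate}[\quad(F1)]\itemsep0.3em
\item If $T$ is of Lie type, of untwisted rank $\rho$ over $\F_q$, then $\log m(T)=\Theta(\rho\log q)$ and $\log|T|=O(\rho^2\log q)$.
\item We have $|\Out T|\le m(T)^{O(1)}$, and at most $x^{O(1)}$ groups $T$ satisfy $m(T)\le x$.
\item The group $T$ has $O(x^2)$ irreducible characters of degree at most $x$.
\end{enumerate}

The next proof adapts to our setting arguments of Feit and Tits (1978) and of Landazuri and Seitz (1974) for linear groups.

\begin{proposition}\label{prop_simple}
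Any nonabelian simple section $T$ of $G$ satisfies $m(T)\le d^{O(1)}$.
\end{proposition}

\begin{proof}
Let $Y$ be minimal among the subgroups of $G$ having a quotient $Y/F\cong T$. Every maximal subgroup of $Y$ contains $F$. Hence $F$ is nilpotent, $Y$ is perfect, and all proper subgroups of $Y$ have index at least $m(T)$. We may assume $m(T)>d^3$. By Lemma~\ref{lem_orbit}(i), the group $Y$ then fixes all visible characters of its normal subgroups of prime power order. In particular, such a subgroup is central as soon as it is abelian.

Suppose that $F$ is not central. Let $R$ be minimal among the noncentral normal subgroups of $Y$ of prime power order. It is nonabelian, so it has a visible nonlinear character $\alpha$. By minimality, $[R,R]$ is central in $Y$. So is the subgroup $Z(\alpha)$ of the elements acting as scalars in $\alpha$, since it is proper in $R$ and normal in $Y$. Thus $R/Z(\alpha)$ is abelian, and its order is $\alpha(1)^2\le d^2$ (Isaacs, 1976, Theorem~2.31). The group $Y$ acts trivially on a set of this size, whence $[R,Y,Y]=1$. As $Y$ is perfect, the three subgroups lemma gives $[R,Y]=1$, a contradiction.

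So $Y$ is a perfect central extension of $T$. We may disregard finitely many groups $T$. If $T$ is the alternating group $A_k$, then [*] gives $\lfloor k/3\rfloor\le2d$. Otherwise $T$ is of Lie type, of rank $\rho$ over $\F_q$, and its characteristic $r$ does not divide $|F|$. Any elementary abelian $r$-subgroup $E\ne1$ of $T$ lifts uniquely to $Y$. By Lemma~\ref{lem_orbit}(i), some nontrivial character of $E$ has at most $d^3$ conjugates under $N_T(E)$.

First take for $E$ the unitriangular subgroup of a subgroup $\SL_2(q)$ or $\PSL_2(q)$ of $T$; for a Suzuki group, take the center of a Sylow $2$-subgroup. All nontrivial characters of $E$ have at least $(q-1)/2$ conjugates, so $q\le 2d^3+1$. If $\rho>8$, the group $T$ is classical and contains a central quotient of $\SL_k(q)$ with $k\ge\rho/2$. There we take for $E$ the unipotent radical $\F_q^{k-1}$ of the stabilizer of a line. Its nontrivial characters are all conjugate, so $q^{k-1}\le d^3+1$. In all cases $q^\rho\le d^{O(1)}$, and (F1) applies.
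\end{proof}

For a finite group $Y$ we write $H^2(Y)=H^2(Y;\C^\times)$, additively. The \textsl{degree} $\deg\delta$ of a class $\delta\in H^2(Y)$ is the least dimension of a nonzero projective representation with class $\delta$. It is unchanged by a change of sign and does not increase under inflation. Tensor products and induction give
$$
\deg(\delta+\delta')\le\deg\delta\cdot\deg\delta',\qquad
\deg\delta\le[Y:Y_1]\,\deg(\delta|_{Y_1})\quad\text{for }Y_1\le Y.
$$
We call $\delta$ \textsl{$p$-primary} when its order is a power of $p$, and we recall four standard facts:
\begin{enumerate}[\quad(P1)]\itemsep0.3em
\item the order of $\delta$ divides the dimension of any projective representation with class $\delta$;
\item a $p$-primary class which vanishes on a Sylow $p$-subgroup is zero;
\item inflation from the quotient by a normal $p'$-subgroup is bijective on $p$-primary classes;
\item in a central extension of $Y$, the preimage of a perfect subgroup commutes with the preimage of its centralizer.
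\end{enumerate}

\begin{lemma}\label{lem_proj}
Let $T$ be a nonabelian finite simple group and let $\delta\in H^2(T)$ be $p$-primary. If the restriction of $\delta$ to a Sylow $p$-subgroup has a projective representation of dimension $e\ge2$, then $\deg\delta\le m(T)^{O(\log e)}$.
\end{lemma}

\begin{proof}
We always have $\deg\delta\le|T|$. By (F1), this suffices unless $T$ is $A_k$ or a classical group in dimension $k$ over $\F_q$, with $k$ large. View $\delta$ as a character of the center of the universal cover of $T$.

Suppose that $T$ is classical and that $\delta$ comes from a character of the center of the matrix group $\SL$, $\SU$, $\mathrm{Sp}$ or $\Omega$. This center acts freely on the nonzero vectors of the natural module. So all its characters occur in the permutation representation on these vectors, and $\deg\delta\le q^{2k}\le m(T)^{O(1)}$.

In the remaining cases with $\delta\ne0$, we have $p=2$, and $\delta$ is nontrivial on the kernel $\langle z\rangle$ of $2.A_k\to A_k$ or of $\mathrm{Spin}\to\Omega$ (with $q$ odd). In the orthogonal case $A_{k-1}$ permutes $k-1$ orthonormal vectors, and its preimage in the spin group is $2.A_{k-1}$. In both cases, consider $s=\lfloor(k-1)/4\rfloor$ Klein four-groups acting on disjoint sets of four letters. The preimage of their product is a central product of $s$ quaternion groups, with center $\langle z\rangle$. Its representations in which $z$ acts as $-1$ have dimension at least $2^s$. Therefore $k=O(\log e)$, and we conclude from $|T|\le m(T)^{O(k)}$.
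\end{proof}

We now come to the main step of the section. A \textsl{frame} is a quadruple $(L,M,R,\alpha)$ such that
\begin{itemize}\itemsep0.2em
\item[-] $L$ is a subgroup of $G$, and $R\le M$ are normal subgroups of $L$;
\item[-] $R$ is a $p$-group and $M/R$ is a $p'$-group;
\item[-] $\alpha\in\Irr(R)$ is nontrivial, visible and $L$-invariant.
\end{itemize}
By Clifford theory, $\alpha$ extends to a projective representation $\hat\alpha$ of $L$ whose factor set is inflated from $L/R$. Taking determinants shows that the resulting class in $H^2(L/R)$ is $p$-primary. By (P3), it is inflated from a unique $p$-primary class $\omega\in H^2(L/M)$, which we call the \textsl{obstruction} of the frame.

Let $\nu$ be the largest ratio $\psi(1)/\alpha(1)$, where $\psi$ is a visible character of a Sylow $p$-subgroup of $L$ lying over $\alpha$. The \textsl{size} of the frame is $\mu(\alpha)\,\nu$. It lies between $1$ and $d^2$.

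\begin{lemma}\label{lem_frame}
There is a number $b\ge1$ with $b=O(\log d)$ such that $\deg\omega\le s^b$ for any frame of size $s$ and obstruction $\omega$.
\end{lemma}

\begin{proof}
We use induction on $[L:M]$. If $L=M$, then $\omega=0$. Otherwise let $N=M'/M$ be a minimal normal subgroup of $L/M$.

\smallskip

\textit{A new frame.} Let $R'$ be a Sylow $p$-subgroup of $M'$ and put $K=N_L(R')$. Then $R'\cap M=R$, and $L=M'K$ by the Frattini argument. Choose a visible $\alpha'\in\Irr(R')$ lying over $\alpha$. Its restriction to $R$ is $e\alpha$, where $e$ is a power of $p$. Let $L'$ be the stabilizer of $\alpha'$ in $K$, and put $i=[K:L']$.

Then $(L',M'\cap L',R',\alpha')$ is a frame to which the induction hypothesis applies. Denote its size by $s'=\mu(\alpha')\nu'$. We view its obstruction $\omega'$ as a class of $M'L'/M'\cong L'/(M'\cap L')$. The group $Y=M'L'/M$ has index at most $i$ in $L/M$. Define the $p$-primary class $\delta\in H^2(Y)$ as $\omega|_Y$ minus the inflation of $\omega'$. We will prove
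\begin{equation}\label{eq_two}
e\,i\,s'\le s\qquad\text{and}\qquad\deg\delta\le e^{b},
\end{equation}
with a suitable $b$ depending only on $d$. The lemma then follows, because
$$
\deg\omega\;\le\; i\,\deg\delta\,\deg\omega'\;\le\; i\,e^b(s')^b\;\le\; s^b.
$$

\textit{The first inequality.} Suppose that the $K$-orbit of $\alpha'$ meets $i_1$ Galois classes, each in $i_2$ characters, so that $i=i_1i_2$. Every member of these classes restricts to $e$ times a Galois conjugate of $\alpha$. Hence
$$
\mu(\alpha)\;\ge\; e\,i_1\,\mu(\alpha').
$$
The number $i_2$ is the order of a group of automorphisms of $\Q(\alpha')$ which fix $\Q(\alpha)$. As $\alpha\ne1$, the latter field contains the $p$-th roots of unity, and so $i_2$ is a power of $p$.

Take Sylow $p$-subgroups $S'$ of $L'$ and $S$ of $K$, with $S'\le S$. Then $S$ is a Sylow subgroup of $L$, the stabilizer of $\alpha'$ in $S$ is $S'$, and $[S:S']\ge i_2$. Let $\psi'$ be a visible character of $S'$ over $\alpha'$, of degree $\nu'\alpha'(1)$. By the Clifford correspondence, $\Ind_{S'}^S\psi'$ is irreducible. It lies over $\alpha$, and it is visible by Frobenius reciprocity. Thus $\nu\ge i_2\nu'$, which gives the first inequality in \eqref{eq_two}.

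\smallskip

\textit{The second inequality.} Put $Y_1=L'M/M$ and $P=R'M/M$. Then $Y=NY_1$, and $P$ is a Sylow $p$-subgroup of $N$ which is normal in $Y_1$. In particular $[Y:Y_1]$ is prime to $p$.

The space $U=\Hom_R(\hat\alpha',\hat\alpha)$ is a projective representation of $L'/R$ of dimension $e$, whose class is the pullback of $\delta$. It is irreducible under $R'/R$, because $\alpha'$ is afforded by $\hat\alpha\otimes U^*$. The kernel $(M\cap L')/R$ of $L'/R\to Y_1$ is a $p'$-group which centralizes $R'/R$. As the orders are coprime, the corresponding operators on $U$ commute, and so this kernel acts by scalars. Hence $U$ is a projective representation of $Y_1$, irreducible under $P$. By (P1) and (P3), its class is $\delta|_{Y_1}$.

If $e=1$, then $\delta=0$ by (P2). If $N$ is a $p$-group, then $Y_1=Y$ and $\deg\delta\le e$. There remains the case where $e>1$ and $N=T_1\times\dots\times T_k$, with all $T_j$ isomorphic to a nonabelian simple group $T$.

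By (P4), the restriction of $U$ to $P$ is a tensor product of irreducible projective representations of the groups $P\cap T_j$. Their dimensions $e_j$ have product $e$. The set $I=\{j: e_j>1\}$ has at most $\log e$ elements, and it is stable under $Y_1$. So $B=\prod_{j\in I}T_j$ and its centralizer $D=C_Y(B)$ are normal in $Y$, and
$$
[Y:B\times D]\;\le\;|\Out T|^{|I|}\,|I|!\,.
$$
The group $P\cap B$ is already irreducible on $U$. By (P4) and Schur's lemma, $D\cap Y_1$ acts on $U$ by scalars, so $\delta$ vanishes on $D\cap Y_1$. This subgroup contains a Sylow $p$-subgroup of $D$, whence $\delta|_D=0$. Using (P4) once more, we obtain
$$
\deg\delta\;\le\;|\Out T|^{|I|}\,|I|!\;\prod_{j\in I}\deg(\delta|_{T_j}).
$$
By Proposition~\ref{prop_simple}, (F2) and Lemma~\ref{lem_proj}, the right-hand side is at most $d^{O(\log e)}=e^{O(\log d)}$. This determines $b$ and proves the second inequality in \eqref{eq_two}.
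\end{proof}

\begin{proposition}\label{prop_minimal}
For any minimal normal subgroup $N$ of $G$, some representation of $G$ of degree $d^{O(\log d)}$ is nontrivial on $N$.
\end{proposition}

\begin{proof}
Suppose first that $N=T_1\times\dots\times T_k$ is nonabelian. The normalizer of $T_1$ has index $k\le2d$ in $G$ and maps to $\Aut T_1$. Take the preimage of a subgroup of index $m(T_1)$ in the group of inner automorphisms. It does not contain $T_1$, and its index in $G$ is at most $2d\,m(T_1)\,|\Out T_1|\le d^{O(1)}$. The permutation representation on its cosets is nontrivial on $N$.

If $N$ is an abelian $p$-group, choose a nontrivial visible character $\alpha$ of $N$. Its stabilizer $L$ has index at most $d^3$, and $(L,N,N,\alpha)$ is a frame. Let $\omega$ be its obstruction. By Lemma~\ref{lem_frame}, the group $L/N$ has a projective representation with class $-\omega$ and dimension at most $d^{2b}$. After normalizing the factor sets, its tensor product with $\hat\alpha$ is a linear representation of $L$ in which $N$ acts through $\alpha$. We induce it to $G$.
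\end{proof}

\section{Building a Single Representation for the Large Primes}\label{sec_large}

Fix an absolute constant $c\ge4$ such that $m(T)$ and $|\Out T|$ are at most $d^c$ for all nonabelian simple sections $T$ of $G$. A prime is \textsl{large} when it exceeds $d^c$. A large prime does not divide $|\Aut T|$, since $T$ embeds in the symmetric group of degree $m(T)$.

\begin{lemma}\label{lem_large}
For a large prime $p$, a Sylow $p$-subgroup $S$ of $G$ is abelian and normal.
\end{lemma}

\begin{proof}
The constituents of $V_S$ have degree less than $p$, so $S$ is abelian and centralizes $O_p(G)$.

Let $R=O_r(G)$ with $r\ne p$, and let $\alpha\in\Irr(R)$ be visible. By Lemma~\ref{lem_orbit}(i), the group $S$ fixes $\alpha$, and so $\alpha$ extends to $RS$. A finite solvable linear group of degree less than $p-1$ has a normal Sylow $p$-subgroup (It\^o, 1953). Hence $[R,S]\le\ker\alpha$ for all visible $\alpha$, that is, $[R,S]=1$.

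By [*], the group $G$ has at most $2d<p$ components. So $S$ normalizes each of them, and it centralizes each of them because $p$ is large. Thus $S$ centralizes the generalized Fitting subgroup of $G$. It therefore lies in the center of that subgroup, and $S=O_p(G)$.
\end{proof}

For a large prime $p$ dividing $|G|$, let $A_p$ be the Sylow $p$-subgroup and $\Lambda_p$ the set of characters given by Lemma~\ref{lem_orbit}(ii). Let $A$ be the product of the groups $A_p$. By the Schur--Zassenhaus theorem, $G=A\rtimes H$ for some subgroup $H$.

Let $E_p$ be the group of elements of order dividing $p$ in $A_p$. Its character group $\hat E_p$ is a semisimple $\F_pH$-module of dimension at most $d$. As $p$ does not divide $|H|$, the Brauer character $\varphi_p$ of this module is an ordinary character of $H$. For $K\le H$, both $\hat E_p^K$ and $E_p^K$ have dimension $\langle\varphi_p|_K,1\rangle$. We denote by $\Sigma(K)$ the set of irreducible constituents of all the restrictions $\varphi_p|_K$, where $p$ runs over the large primes dividing $|G|$.

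Our aim is to bound $|\Sigma(H)|$ independently of the number of primes. The next lemma is the only place in Sections~\ref{sec_model}--\ref{sec_large} where smoothness enters.

\begin{lemma}\label{lem_smooth}
If the action is smooth, then $|\Sigma(Q)|\le d^{O(1)}$ for any subgroup $Q$ of $H$ of prime power order.
\end{lemma}

\begin{proof}
Let $Q$ be a $q$-group. It permutes each set $\Lambda_p$, so $Q/C_Q(A)$ has exponent at most $d$. In particular, any member of $\Sigma(Q)$ has at most $d$ Galois conjugates.

Assume first that $Q$ fixes a point $x$ of $X$. Let $W$ be the complexified tangent space at $x$, and put $W'=W\oplus\End W$. We claim that any $\theta\in\Sigma(Q)$ has a Galois conjugate which occurs in $W'$. This gives $|\Sigma(Q)|\le d(d+d^2)$.

The claim is clear for $\theta=1$. Let $\theta\ne1$ occur in $\varphi_p|_Q$, and write $\theta=\Ind_K^Q\lambda$ with $\lambda\ne1$ linear. Put $P=\ker\lambda$, and let $Z/P$ be the subgroup of order $q$ of $K/P$. Since $\lambda$ occurs in $\varphi_p|_K$, we have $E_p^P\ne E_p^Z$. So the group $B=[E_p^P,Z]$ is nontrivial. It is normalized by $K$ and centralized by $P$, and $[B,Z]=B$ by coprimality.

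We show that $(W')^P\ne(W')^Z$. This is clear if $W^P\ne W^Z$. Otherwise the closed submanifolds $X^Z\subseteq X^P$ have the same dimension at $x$. Both are mod~$q$ homology spheres, so they are both connected or they both consist of two points. Thus $X^Z=X^P$. Now $B$ preserves $X^P$, on which $Z$ acts trivially. Hence $B=[B,Z]$ also acts trivially on $X^P$, and in particular it fixes $x$. So $BK$ acts faithfully on $W$. The projections of $W$ onto the weight spaces of $B$ are elements of $\End W$ fixed by $P$. They are not all fixed by $Z$, because $Z$ acts nontrivially on $B$. Again $(W')^P\ne(W')^Z$.

It follows that a faithful character of the cyclic group $K/P$, that is, a Galois conjugate of $\lambda$, occurs in $W'|_K$. Frobenius reciprocity proves the claim.

For a general $Q$, write some irreducible constituent of $V_Q$ as $\Ind_K^Q\lambda$ with $\lambda$ linear, and put $Q_0=\ker\lambda$. Then $n(Q_0)>0$, so $Q_0$ has a fixed point. Since $[Q:K]\le d$ and $K/Q_0$ is cyclic, the subgroup $Q_1=Q_0\,C_Q(A)$ has index at most $d^2$ in $Q$. Therefore $|\Sigma(Q)|\le d^2|\Sigma(Q_1)|=d^2|\Sigma(Q_0)|$.
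\end{proof}

To pass from the Sylow subgroups to $H$, we need short normal series. For a simple group $T$, abelian or not, let $O^T(Y)$ be the smallest normal subgroup of $Y$ whose quotient is a direct power of $T$. The operation $O^T$ commutes with surjective homomorphisms. Moreover, if $N$ is normal in $Y$, then $O^T(N)$ is a normal subgroup of $O^T(Y)$.

We say that the sequence $(T_1,\dots,T_\ell)$ \textsl{kills} $Y$ when $O^{T_\ell}\cdots O^{T_1}(Y)=1$. A sequence which kills $Y/N$, followed by one which kills $N$, kills $Y$. In particular any group is killed by the list of its composition factors, read from the top.

\begin{lemma}\label{lem_word}
Any transitive permutation group $\Gamma$ of degree $k$ is killed by a sequence of at most $3\log k$ simple sections of $\Gamma$.
\end{lemma}

\begin{proof}
Let $k>1$. Take a system of blocks of least size $k_1>1$, possibly with $k_1=k$, and let $N$ be the kernel of the action on the set of blocks. The groups induced by $N$ on the various blocks are all isomorphic to one normal subgroup of a primitive group of degree $k_1$. Such a primitive group has composition length at most $\frac83\log k_1$ (Glasby, Praeger, Rosa and Verret, 2018). So a single sequence of at most this length kills all the induced groups, and hence kills $N$. We conclude by applying induction to $\Gamma/N$, which is transitive of degree $k/k_1$.
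\end{proof}

Let $J$ be an irreducible summand of $\hat E_p$, and $\chi$ a constituent of its Brauer character. All the constituents are Galois conjugate, so for any $K\le H$,
\begin{equation}\label{eq_fixed}
J^K\ne0\quad\Longleftrightarrow\quad\langle\chi|_K,1\rangle>0.
\end{equation}
The condition on the right does not involve $p$. Some element of $\Lambda_p$, restricted to $E_p$, has a nonzero projection in $J$, and its stabilizer has index at most $d$. We may thus select, for each $\chi\in\Sigma(H)$, a subgroup $K_\chi$ with
$$
[H:K_\chi]\le d\qquad\text{and}\qquad\langle\chi|_{K_\chi},1\rangle>0.
$$

\begin{lemma}\label{lem_count}
If the action is smooth, then $|\Sigma(H)|\le d^{O(\log d)}$.
\end{lemma}

\begin{proof}
Any $\chi\in\Sigma(H)$ has degree at most $d$ and factors through the transitive group induced on $H/K_\chi$. By Lemma~\ref{lem_word}, some sequence $(T_1,\dots,T_\ell)$ with $\ell\le3\log d$ kills this group. Each $T_i$ is cyclic of order at most $d$, or is a nonabelian simple section of $G$. By Proposition~\ref{prop_simple} and (F2), there are $d^{O(\log d)}$ such sequences. We fix one and count the corresponding characters $\chi$.

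Put $H_0=H$ and $H_i=O^{T_i}(H_{i-1})$. Put $\chi_0=\chi$, and let $\chi_i$ be an irreducible constituent of $\chi_{i-1}|_{H_i}$. Then $\chi_\ell=1$, and the integers $e_i=\chi_{i-1}(1)/\chi_i(1)$ have product at most $d$. There are at most $d^\ell$ possible sequences $(e_i)$, and again we fix one. It now suffices to show that, for a given $\chi_i$, there are at most $d^{O(1+\log e_i)}$ possibilities for $\chi_{i-1}$.

Suppose that $T_i$ has prime order $q$, and fix a Sylow $q$-subgroup $Q$ of $H_{i-1}$. Then $H_{i-1}=H_iQ$. The character $\chi_{i-1}$ lies over some $\beta\in\Sigma(Q)$, for which Lemma~\ref{lem_smooth} leaves $d^{O(1)}$ possibilities. By Mackey's formula, the number of irreducible characters lying over both $\chi_i$ and $\beta$ is at most
$$
\big\langle\Ind_{H_i}^{H_{i-1}}\chi_i,\ \Ind_Q^{H_{i-1}}\beta\big\rangle
\;=\;\big\langle\chi_i|_{H_i\cap Q},\ \beta|_{H_i\cap Q}\big\rangle\;\le\;d^2.
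$$

Suppose now that $T_i$ is nonabelian, so that $H_{i-1}/H_i\cong T_i^k$ with $k\le2d$. Fix one candidate $\gamma_0$ for $\chi_{i-1}$, and let $\gamma$ be any candidate. Then $\Hom_{H_i}(\gamma_0,\gamma)$ is a nonzero representation of $T_i^k$ of dimension at most $e_i^2$. If $\tau$ is one of its irreducible constituents, $\gamma$ occurs in $\tau\otimes\gamma_0$. As $\gamma(1)=\gamma_0(1)$, each $\tau$ accounts for at most $e_i^2$ candidates. Finally, $\tau$ has at most $2\log e_i$ nontrivial tensor factors, each of degree at most $d^2$. By (F3), there are at most $d^{O(\log e_i)}$ possibilities for $\tau$.
\end{proof}

\begin{proposition}\label{prop_large}
Some representation of $G$ of degree at most $dw$ is faithful on $A$, where $w$ is the number of primes dividing $|G|$. If the action is smooth, some representation of $G$ of degree $d^{O(\log d)}$ is faithful on $A$.
\end{proposition}

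\begin{proof}
A linear character $\lambda$ of $A$ which is fixed by $K\le H$ extends to $AK$. By inducing it we get a representation of $G$ of degree $[H:K]$, whose restriction to $A$ contains all the $H$-conjugates of $\lambda$. For the first assertion, apply this to one character in each orbit of each $\Lambda_p$, with $K$ its stabilizer.

For the second assertion, decompose each $\hat E_p$ into irreducible summands $J_{p,j}$, indexed by some of the integers $1\le j\le d$. Choose a constituent $\chi_{p,j}$ of the Brauer character of $J_{p,j}$. By \eqref{eq_fixed}, the subgroup $K_{\chi_{p,j}}$ fixes a nonzero element of $J_{p,j}$. By coprimality, this element extends to a character $\lambda_{p,j}$ of $A_p$ fixed by the same subgroup. For $\chi\in\Sigma(H)$ and $1\le j\le d$, the character
$$
\lambda_{\chi,j}\;=\;\prod_{p\,:\,\chi_{p,j}=\chi}\lambda_{p,j}
$$
of $A$ is fixed by $K_\chi$, so it yields a representation of $G$ of degree at most $d$.

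The sum of these representations has degree at most $d^2|\Sigma(H)|$, and we apply Lemma~\ref{lem_count}. The characters of $E_p$ occurring in the sum generate every $J_{p,j}$. So the sum is faithful on each $E_p$, and therefore on $A$.
\end{proof}

\section{Building a Bundle of Rank Two for $\SL_2(q)$}\label{sec_bundle}

In this section $q\ge11$ is a prime congruent to $3$ modulo $8$. We put $\tilde T=\SL_2(q)$ and $T=\PSL_2(q)$. The nontrivial irreducible representations of $\tilde T$ have degrees between $(q-1)/2$ and $q+1$. Nevertheless, $\tilde T$ acts faithfully on a bundle of rank two over a contractible manifold of small dimension.

We combine three known tools: the Brauer lift of the natural representation (Green, 1955), the acyclic complexes of Oliver and Segev (2002), and the thickening of a contractible complex to a disk (as in Oliver, 1975). Sadofschi Costa (2021) glues unitary representations over the same acyclic complexes, for another purpose.

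\begin{proposition}\label{prop_bundle}
The group $T$ acts smoothly and faithfully on a compact, contractible manifold $D$ of dimension $O(q\log q)$ which carries a smooth, $\tilde T$-equivariant Hermitian bundle $\xi$ of complex rank $2$, with $-I$ acting as $-1$ on the fibers.
\end{proposition}

\begin{proof}
\textit{A contractible complex.} Oliver and Segev (2002, Example~3.5) give an acyclic $T$-CW-complex of dimension $2$ with four orbits of vertices, four orbits of edges and one free orbit of $2$-cells. The vertex stabilizers are a Borel subgroup, dihedral groups of orders $q-1$ and $q+1$, and $A_4$.

Attach finitely many free orbits of $2$-cells to make the complex simply connected. Its second homology group is then a free $\mathbb{Z}T$-module. By the Hurewicz theorem, we can attach free orbits of $3$-cells along a basis. The result is a finite, contractible $T$-complex $Y$ of dimension $3$. All its cells of dimension $2$ or $3$ lie in free orbits, and its stabilizers are proper subgroups falling into at most nine conjugacy classes.

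\smallskip

\textit{The bundle.} Fix an embedding $\iota:\F_{q^2}^\times\to\C^\times$. For $g\in\tilde T$ with eigenvalues $a$ and $a^{-1}$, put
$$
\beta(g)\;=\;\iota(a)+\iota(a)^{-1}.
$$
The stabilizer in $\tilde T$ of any vertex has a homomorphism to $\SU(2)$ with character $\beta$. If its order is prime to $q$, this holds because its Brauer characters are ordinary characters. For the upper triangular group, take $g\mapsto\mathrm{diag}(\iota(g_{11}),\iota(g_{11})^{-1})$.

On the stabilizer of an edge, the homomorphisms coming from the two ends have the same character, so they are conjugate in $\SU(2)$. We can therefore glue them into an equivariant $\SU(2)$-bundle over the $1$-skeleton of $Y$. Since $\beta(-I)=-2$, the element $-I$ acts as $-1$.

All $\SU(2)$-bundles over $S^1$ and $S^2$ are trivial. So the bundle extends over one cell in each remaining orbit. The stabilizer of such a cell is $\{\pm I\}$, and we transport the extension to the other cells of the orbit. This gives an equivariant bundle over $Y$.

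\smallskip

\textit{The manifold.} By equivariant simplicial approximation of the attaching maps, we replace $Y$ with a $T$-homotopy equivalent simplicial complex, having the same dimension and the same stabilizers. After a barycentric subdivision, the vertices of any simplex lie in distinct orbits.

Any subgroup of $T$ is the stabilizer of a vector in the real regular representation. It is then the intersection of the stabilizers of the irreducible components of this vector, and at most $\log|T|$ components are needed. Real irreducible representations of $T$ have dimension at most $2(q+1)$. So there is an orthogonal representation $W$ of dimension $O(q\log q)$ in which the stabilizer of any vertex $v$ of $Y$ is the stabilizer of some unit vector $u_v$.

The equivariant maps $Y\to W$ which are affine on simplices separate the points of $Y$. Indeed, two distinct points have different barycentric coordinates at some vertex $v$. They are separated by the map sending $gv$ to $gu_v$ and all other vertices to $0$. Thus the $7$-tuples of such maps which fail to separate a given pair of points form a linear subspace of codimension at least $7$. The pairs of points form a semialgebraic set of dimension $6$, so a generic $7$-tuple embeds $Y$ in $W^7$.

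Let $D$ be a smooth, invariant, regular neighborhood of the image. It retracts equivariantly onto $Y$ by deformation. We pull the bundle back to $D$ and give it a smooth equivariant structure.
\end{proof}

\section{Building the Faithful Representation and the Polytope}\label{sec_proof}

We first prove Theorem~\ref{theorem}(i) and (ii). Let $N_0$ be the product of the minimal normal subgroups of $G$ which are not contained in $A$. It is a direct product of nonabelian simple groups and of groups of prime order at most $d^c$. By [*], its composition length is at most $2d(d^c+1)$.

Start with the representation given by Proposition~\ref{prop_large}. As long as the kernel meets $N_0$ nontrivially, choose a minimal normal subgroup of $G$ in the intersection and add the representation given by Proposition~\ref{prop_minimal}. The intersection shrinks each time, so we stop after $d^{O(1)}$ steps. The final kernel contains no minimal normal subgroup, and so it is trivial. We have a faithful representation of degree at most $d^{O(\log d)}+dw$ in general, and $d^{O(\log d)}$ for a smooth action. Viewing it as a real representation doubles the dimension. This proves (i) and (ii).

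We now prove (iii). For large $d$, put $t=\lfloor\log d\rfloor-2$. By the prime number theorem for arithmetic progressions, there is a prime $q\equiv3\pmod8$ between $d/\log^3d$ and $2d/\log^3d$. Let $G_d$ be the central product of $t$ copies of $\SL_2(q)$:
$$
G_d\;=\;\SL_2(q)^t\,\big/\,\{(\varepsilon_1I,\dots,\varepsilon_tI):\ \varepsilon_j=\pm1,\ \varepsilon_1\cdots\varepsilon_t=1\}.
$$
Then $\log|G_d|=O(\log^2d)$. A faithful representation of $G_d$ has an irreducible constituent in which the central involution acts as $-1$. This constituent is a tensor product of $t$ irreducible representations of $\SL_2(q)$, none of which is trivial. Therefore
$$
\rdim(G_d)\;\ge\;\Big(\frac{q-1}2\Big)^{t}\;=\;d^{\,(1-o(1))\log d}.
$$

Take $D$ and $\xi$ from Proposition~\ref{prop_bundle}. The external tensor product of $t$ copies of $\xi$ is a bundle over $D^t$ of real rank $2^{t+1}\le d/2$. The group $G_d$ acts on it faithfully: $\PSL_2(q)^t$ is faithful on the base, and the central involution acts as $-1$ on the fibers. The base has dimension $O(tq\log q)=O(d/\log d)$. So the unit disk bundle has dimension less than $d$ when $d$ is large.

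Multiply this disk bundle by a cube with trivial action, so as to reach dimension $d$, and round the corners equivariantly. We obtain a compact contractible manifold. Its boundary is the double of a contractible manifold, so it is simply connected. By the $h$-cobordism theorem (Milnor, 1965), our manifold is diffeomorphic to the $d$-dimensional disk. A diffeomorphism of finite order which is the identity on the boundary is the identity. Hence $G_d$ acts smoothly and faithfully on $S^{d-1}$.

This sphere has an equivariant smooth triangulation (Illman, 1978), which is a PL sphere. Adiprasito and Izmestiev (2015) show that some iterated barycentric subdivision of any PL sphere is the boundary complex of a convex polytope. So $G_d$ is a subgroup of the combinatorial automorphism group of a convex $d$-polytope. Finally, for $d\ge3$, any such subgroup is the full combinatorial automorphism group of another convex $d$-polytope (Schulte, Sober\'on and Williams, 2021, Theorems~3.1 and~3.2). This completes the proof of Theorem~\ref{theorem}.\hfill$\square$

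\medskip

Two points remain open. The first is the best constant in (i). By (iii) it is asymptotically at least $1$, and we have not optimized it.

The second is whether the term $2dw$ in (ii) is needed. As $w\le\log|G|$, this term is absorbed by the first one whenever $\log|G|\le d^{O(\log d)}$, and in particular for the groups $G_d$. A bound for polytopes which depends only on $d$ also follows from our proof, but it is much weaker. In the abelian steps of Lemma~\ref{lem_count}, one may replace Lemma~\ref{lem_smooth} with the estimate $[H_{i-1}:H_i]\le d^{2d}$ given by [*]. This shows that the combinatorial automorphism group of any convex $d$-polytope is the isometry group of a convex polytope of dimension $d^{O(d\log d)}$.

\section*{References}
\begingroup
\small\parindent0pt\parskip0.35em

Adiprasito, K.A., Izmestiev, I. (2015). Derived subdivisions make every PL sphere polytopal. \textit{Israel J. Math.} 208. arXiv:1311.2965.

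Chirvasitu, A., Ladisch, F., Sober\'on, P. (2021). Finite groups as prescribed polytopal symmetries. \textit{Israel J. Math.} 245. arXiv:1907.10022.

Doignon, J.-P. (2018). Any finite group is the group of some binary, convex polytope. \textit{Discrete Comput. Geom.} 59. arXiv:1602.02987.

Dotzel, R.M., Hamrick, G.C. (1981). $p$-group actions on homology spheres. \textit{Invent. Math.} 62, 437--442.

Feit, W., Tits, J. (1978). Projective representations of minimum degree of group extensions. \textit{Canad. J. Math.} 30, 1092--1102.

Glasby, S.P., Praeger, C.E., Rosa, K., Verret, G. (2018). Bounding the composition length of primitive permutation groups and completely reducible linear groups. \textit{J. London Math. Soc.} 98, 557--572.

Green, J.A. (1955). The characters of the finite general linear groups. \textit{Trans. Amer. Math. Soc.} 80, 402--447.

Guazzi, A., Zimmermann, B. (2013). On finite simple groups acting on homology spheres. \textit{Monatsh. Math.} 169, 371--381.

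Illman, S. (1978). Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group. \textit{Math. Ann.} 233, 199--220.

Isaacs, I.M. (1972). The number of generators of a linear $p$-group. \textit{Canad. J. Math.} 24, 851--858.

Isaacs, I.M. (1976). \textit{Character Theory of Finite Groups}. Academic Press.

It\^o, N. (1953). On a theorem of H.F.~Blichfeldt. \textit{Nagoya Math. J.} 5, 75--77.

Kleidman, P., Liebeck, M. (1990). \textit{The Subgroup Structure of the Finite Classical Groups}. Cambridge University Press.

Landazuri, V., Seitz, G.M. (1974). On the minimal degrees of projective representations of the finite Chevalley groups. \textit{J. Algebra} 32, 418--443.

Liebeck, M.W., Shalev, A. (2005). Fuchsian groups, finite simple groups and representation varieties. \textit{Invent. Math.} 159, 317--367.

Milnor, J. (1965). \textit{Lectures on the $h$-Cobordism Theorem}. Princeton University Press.

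Mundet i Riera, I. (2019). Finite group actions on homology spheres and manifolds with nonzero Euler characteristic. \textit{J. Topol.} 12. arXiv:1403.0383.

Oliver, R. (1975). Fixed-point sets of group actions on finite acyclic complexes. \textit{Comment. Math. Helv.} 50, 155--177.

Oliver, B., Segev, Y. (2002). Fixed point free actions on $\mathbb{Z}$-acyclic $2$-complexes. \textit{Acta Math.} 189, 203--285.

Reeh, S.P., Yal\c{c}{\i}n, E. (2018). Representation rings for fusion systems and dimension functions. \textit{Math. Z.} 288. arXiv:1603.08237.

Sadofschi Costa, I. (2021). Group actions on contractible $2$-complexes I. arXiv:2102.11458.

Schulte, E., Sober\'on, P., Williams, G.I. (2021). Prescribing symmetries and automorphisms for polytopes. \textit{Contemp. Math.} 764. arXiv:1902.05439.

Schulte, E., Williams, G.I. (2015). Polytopes with preassigned automorphism groups. \textit{Discrete Comput. Geom.} 54. arXiv:1505.06253.

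Zimmermann, B. (2017). On topological actions of finite, non-standard groups on spheres. \textit{Monatsh. Math.} 183. arXiv:1602.04599.

\endgroup

\end{document}
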